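\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SU}{\mathit{SU}}
\newcommand{\SO}{\mathit{SO}}
\newcommand{\CS}{\mathrm{CS}}
\newcommand{\Is}{I^{\#}}
\newcommand{\para}[1]{\par\medskip\noindent\textbf{#1}\quad}

\title{The Chern--Simons filtration and small Dehn surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all surgeries of slope $|r|<11$ on knots in $S^3$ whose
fundamental group has no non-abelian representation in $\SU(2)$. Apart from
surgeries on the unknot, they are the known examples on the torus knots
$T_{2,\pm3}$ and $T_{2,\pm5}$. In particular, every surgery of slope $|r|<5$
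on a non-trivial knot has such a representation. Both bounds are sharp, and
nothing is assumed about the numerator of $r$ or the Alexander polynomial.
\end{abstract}

\maketitle

\section{Introduction}

Write $Y_r$ for the result of Dehn surgery with rational slope $r$ on a knot
$K\subset S^3$. Call a manifold \emph{$\SU(2)$--abelian} if every homomorphism
from its fundamental group to $\SU(2)$ has abelian image. Kronheimer and Mrowka
\cite{KM-P} established Property~P by producing a non-trivial homomorphism
$\pi_1(Y_1)\to\SO(3)$ for every non-trivial $K$. Since $Y_1$ is a homology
sphere, their theorem says that $Y_1$ is not $\SU(2)$--abelian. On the other
hand, $5$--surgery on the right-handed trefoil is a lens space. Baldwin, Li,
Sivek and Ye \cite{BLSY} expected this to be the first exception:

\begin{conj}\label{conj:five}
For a non-trivial knot $K$ and $|r|<5$, the manifold $Y_r$ is not
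$\SU(2)$--abelian.
\end{conj}

We prove this conjecture, and go on to find all the exceptions with $|r|<11$.
The proof draws on: (a) Floer's holonomy perturbations
\cite{Floer,BD}, used as in \cite{KM-Dehn}; (b) the filtration of instanton
homology by the Chern--Simons functional; (c) results on instanton L--space
knots due to Baldwin and Sivek \cite{BS-L,BS-conc}, Li and Ye \cite{LY-large},
and Farber, Reinoso and Wang \cite{FRW}; and (d) Herald's count of flat
connections on a knot exterior \cite{Herald1,Herald2}. Passing to the mirror
image changes the sign of $r$, so we state the result for $r\ge0$.

\begin{thm}\label{thm:main}
Suppose $K$ is non-trivial and $0\le r<11$. Then $Y_r$ is $\SU(2)$--abelian if
and only if either
\begin{enumerate}
\item $K=T_{2,3}$, and $r$ is $6$ or $6+1/n$ for a non-zero integer $n$; or
\item $K=T_{2,5}$, and $r$ is $10$ or $10+1/n$ for a non-zero integer $n$.
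\end{enumerate}
In particular, Conjecture~\ref{conj:five} is true.
\end{thm}

The statement fails at $r=11$, where $T_{3,4}$ has a lens space surgery. For
larger slopes the method gives the following.

\begin{thm}\label{thm:discrete}
There is a set $\mathcal{E}$ of rational numbers, independent of $K$ and
meeting each bounded interval in a finite set, with the following property. If
$K$ is non-trivial, $r\notin\mathcal{E}$ and $Y_r$ is $\SU(2)$--abelian, then
$Y_r$ is an instanton L--space, $K$ is fibered, and $|r|>2g(K)$.
\end{thm}

\para{Remarks}
Kronheimer and Mrowka extended their theorem to all slopes $|r|\le2$ in
\cite{KM-Dehn}, and asked about the slopes $3$ and $4$. These were settled in
\cite{BLSY} and \cite{BS-L} respectively. Building on those papers, Farber,
Reinoso and Wang \cite{FRW} obtained Conjecture~\ref{conj:five} for slopes
$p/q$ with $p$ a prime power. Li and Ye \cite{LY-fields} treated slopes in
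$[0,6)$ with $p$ a prime power or twice a prime power. The condition on $p$
guarantees that the abelian representations of $\pi_1(Y_r)$ are
\emph{non-degenerate}: the Alexander polynomial does not vanish at the square
of any $p$th root of unity. Under that hypothesis an $\SU(2)$--abelian surgery
is an instanton L--space \cite{BS-Stein}. Ghosh and Miller Eismeier \cite{GME}
showed that a non-degenerate $\SU(2)$--abelian surgery has
$|r|>4\lceil g(K)/2\rceil$. Together with \cite{FRW}, this gives the
non-degenerate case of Theorem~\ref{thm:main} for $r\le 8$. For $8<r<11$, the
theorem appears to be new even in the non-degenerate case.

The main new step is the treatment of degenerate representations. We make no
attempt to compute their contribution to Floer homology. Instead, we move the
surgery line through a family of parallel lines in the pillowcase, and follow a
min-max critical value of odd degree. This value changes slowly, and it must
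repeatedly coincide with the value of the functional at a degenerate abelian
representation. For $r<11$ the resulting congruences have no solution. The
estimate for min-max values is modelled on the one in symplectic topology
\cite{Schwarz}. The Chern--Simons filtration has been applied to other problems
in \cite{Daemi,NST,DLME}, and pillowcase arguments descending from
\cite{KM-Dehn} are found in \cite{Lin,SZ}.

One would expect, in the spirit of a conjecture of Zhang \cite{Zhang}, that
$\mathcal{E}$ can be taken to be empty. We do not prove this. At large even
integer slopes, for example, our congruences are vacuous.

\section{Representations and instanton homology}

\subsection{Representations of the knot group}

Throughout, $K$ is a non-trivial knot, with genus $g$, exterior $E$, meridian
$\mu$ and longitude $\lambda$. Its symmetrized Alexander polynomial is
$\Delta$, with $\Delta(1)=1$. We call $x\in(0,1)$ a \emph{root} if
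$\Delta(e^{2\pi ix})=0$. For $a\in(0,1)$, let $N(a)$ be the number of roots in
$(0,\min(a,1-a)]$, counted with multiplicity. Then $N(a)\le g$. The
Tristram--Levine signature $\sigma(a)$ at $e^{2\pi ia}$ vanishes for small $a$,
is symmetric about $1/2$, and jumps across a root by at most twice the
multiplicity. So if $a$ is not a root,
\begin{equation}\label{eq:sig}
   |\sigma(a)|\le 2N(a).
\end{equation}

Put $\gamma(x)=\mathrm{diag}(e^{2\pi ix},e^{-2\pi ix})$. A representation
$\rho\colon\pi_1(E)\to\SU(2)$ with $\rho(\mu)=\pm1$ is central. Any other is
conjugate to one with
\[
   \rho(\mu)=\gamma(a/2),\qquad \rho(\lambda)=\gamma(b),
\]
for a unique point $(a,b)$ of the cylinder $C=(0,1)\times\R/\Z$. The abelian
representations lie over the line $b=0$. Let $Z\subset C$ be the image of the
irreducible ones.

An abelian character with parameter $a\in[0,1]$ can be a limit of irreducible
characters only if $a$ is a root \cite{Klassen}. The union $\bar Z$ of $Z$ with
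the points $(x,0)$, for $x$ a root, is therefore compact. At a \emph{simple}
root, the irreducible $\SU(2)$ characters near the abelian character form a
single arc, with one end at the abelian character \cite{FK,HPS}.

We shall intersect $Z$ with the graphs of certain functions. For an integer
$m\ge1$, put $\beta_*(a)=m+\frac12-ma$. A \emph{profile of height $m$} is a
smooth function
\[
   \beta\colon[0,1]\to(0,m+1)
\]
which agrees with $\beta_*$ near $0$ and $1$, and takes each of the values
$n=1,\dots,m$ at exactly one point $a_n$, where its derivative is negative. The
$a_n$ are the \emph{crossings} of $\beta$. The profile is \emph{clear} if its
graph, projected to $C$, misses $Z$.

\subsection{Herald's theorem}

After a small generic perturbation in the interior of $E$, the irreducible flat
connections on $E$ form an oriented $1$--manifold. We need the following facts
about its image in $C$.

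\begin{thm}[Herald \cite{Herald1,Herald2}]\label{thm:Herald}
There are $1$--chains $\Gamma$ in $C$, lying arbitrarily close to $\bar Z$ and
with boundary arbitrarily close to $\{(x,0): x\text{ a root}\}$, with these
properties. The intersection number of $\Gamma$ with the circle
$\{a\}\times\R/\Z$ is $\pm\sigma(a)/2$, for $a$ outside a prescribed
neighborhood of the roots. Its intersection number with the arc $b=-a/2$ is
$\pm\Delta''(1)$.
\end{thm}

Herald works in the torus that double-covers the pillowcase, of which $C$ is
one half. The last intersection number is the signed count of irreducible flat
connections on $Y_1$. This is twice the Casson invariant \cite{Taubes}, and its
value comes from Casson's surgery formula \cite{AM}.

\begin{cor}\label{cor:Casson}
If $\beta$ is a clear profile and none of its crossings is a root, then
$|\Delta''(1)|\le\sum_n N(a_n)$.
\end{cor}

\begin{proof}
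The graph of $\beta$ misses $\bar Z$, so we may assume that it misses $\Gamma$.
Deform the graph vertically into the staircase made of the line $b=1/2$ and the
circles $\{a_n\}\times\R/\Z$. This homotopy meets the line $b=0$ only at the
crossings. The line $b=1/2$ can in turn be deformed to the arc $b=-a/2$ without
meeting $b=0$ in $C$. We may assume that both homotopies miss $\partial\Gamma$.
Thus $0=\pm\Delta''(1)+\sum_n\pm\sigma(a_n)/2$, and we apply \eqref{eq:sig}.
\end{proof}

\subsection{Instanton L--space knots}

Let $Y$ be a rational homology sphere and $w\subset Y$ a closed curve. Put
$M=Y\#T^3$, and let $w'$ be a circle $\{\mathrm{pt}\}\times S^1$ in
$T^3=T^2\times S^1$. Consider connections with fixed determinant in a $U(2)$
bundle on $M$ whose first Chern class is dual to $w\cup w'$, and gauge
transformations of determinant $1$. We normalize the Chern--Simons functional
$\CS$ so that its group of periods is $\Z$. Dividing only by gauge
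transformations of degree zero, we obtain a real-valued functional and
$\Z$--graded Floer groups $I_d$, periodic with period $8$. We use complex
coefficients.

The sum $I_0\oplus\dots\oplus I_7$ consists of two copies of the framed
instanton homology $\Is(Y,w)$, exchanged by an involution of degree $4$
\cite{KM-knot,Scaduto}. Scaduto \cite{Scaduto} showed that $\Is(Y,w)$ has Euler
characteristic $|H_1(Y)|$ for every $w$. We fix the parity of the grading so
that
\begin{equation}\label{eq:Euler}
   \sum_{d=0}^{7}(-1)^d\dim I_d=2|H_1(Y)|.
\end{equation}
The manifold $Y$ is an \emph{instanton L--space} if $\dim\Is(Y)=|H_1(Y)|$, with
$w$ empty. We call $K$ an \emph{instanton L--space knot} if $Y_r$ is an
instanton L--space for some $r>0$.

\begin{thm}\label{thm:Lknots}
Let $K$ be an instanton L--space knot of genus $g\ge1$.
\begin{enumerate}
\item {\rm\cite{BS-L,BS-conc}} The knot $K$ is fibered, and $Y_r$ is an
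instanton L--space for all $r\ge2g-1$. For integers $1\le n\le 2g-1$, we have
$\dim\Is(Y_n)=4g-2-n$.
\item {\rm\cite{LY-large}} There are integers $0<n_1<\dots<n_k=g$ with
\[
   \Delta(t)=(-1)^k+\sum_{j=1}^k(-1)^{k-j}(t^{n_j}+t^{-n_j}).
\]
\item {\rm\cite{BS-L,FRW}} If $g\le2$, then $K$ is $T_{2,3}$ or $T_{2,5}$.
\end{enumerate}
\end{thm}

From now on $Y=Y_{2m}$ with $m\ge1$, and $w$ is parallel to the core of the
surgery solid torus.

\begin{cor}\label{cor:genus}
If $\dim\Is(Y_{2m},w)=2m$, then $K$ is an instanton L--space knot and $g\le m$.
\end{cor}

\begin{proof}
There are surgery exact triangles relating $\Is(Y_{2m},w)$ and $\Is(S^3)$ to
each of $\Is(Y_{2m\pm1})$; see \cite{Scaduto}. Indeed, adding a meridian of $K$
to the curve that specifies the bundles changes the bundle on $Y_{2m}$, while
the other manifolds carry only the trivial $\SO(3)$ bundle. It follows that
$\dim\Is(Y_{2m\pm1})\le2m+1$, so $Y_{2m+1}$ is an instanton L--space. If
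$g\ge m+1$, then Theorem~\ref{thm:Lknots} gives $\dim\Is(Y_{2m-1})\ge2m+3$, a
contradiction.
\end{proof}

\subsection{Critical values}

Our aim in this subsection is the following proposition.

\begin{prop}\label{prop:minmax}
Suppose $\dim\Is(Y_{2m},w)>2m$, and let $\eta>0$. There is a real-valued
function $c$ on the set of clear profiles of height $m$ such that:
\begin{enumerate}
\item each clear $\beta$ has a crossing $a_n$ which is a root, and for which
$c(\beta)$ is within $\eta$ of $\int_0^{a_n}(\beta-n)\,da$ modulo $\Z$;
\item for any two clear profiles $\beta$ and $\tilde\beta$,
\[
   c(\tilde\beta)-c(\beta)\le
   \eta+\max_{0\le x\le1}\int_0^x(\tilde\beta-\beta)\,da.
\]
\end{enumerate}
\end{prop}

We first associate a perturbation of $\CS$ to each profile $\beta$. Write
$Y=E\cup V$, where $V$ is the surgery solid torus. Give $V$ a product structure
in which the circle factor is $\mu$ and the disk factor has boundary
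$\mu^{2m}\lambda$. Let $w$ be one of the circles of this product, and let
$U=S^1\times D\subset V$ be a thinner product solid torus disjoint from $w$.
Orient $M$ by the product orientation of $U$; the dimension of the Floer
homology does not depend on this choice. Away from $w\cup w'$, we regard our
connections as $\SU(2)$ connections with holonomy $-1$ on small loops linking
these curves.

Set $H(a)=\int_0^a(\beta-\beta_*)$. This is constant near both ends of $[0,1]$,
so $\gamma(a/2)\mapsto H(a)$ defines a smooth class function on $\SU(2)$.
Evaluate it on the holonomy along the circles $S^1\times\{y\}$, and integrate
over $y\in D$ against a non-negative $2$--form $\nu$ of integral $1$ supported
in the interior. The result is a gauge-invariant function $\Phi_H$ of the
connection.

The critical points of $\CS+\Phi_H$ are described in \cite{BD} (see also
\cite{KM-Dehn}). They correspond to flat connections on the complement of $U$
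whose holonomies along $S^1$ and $\partial D$ are simultaneously conjugate to
$\gamma(a/2)$ and $\gamma(H'(a))$, for some $a$. On $U$ they have the form
\begin{equation}\label{eq:diag}
   \mathrm{diag}(2\pi i\theta,-2\pi i\theta),\qquad
   \theta=\tfrac12a\,ds+\theta_D,\qquad d\theta=\xi\nu,
\end{equation}
with $\xi=H'(a)$. Here $s\in\R/\Z$ and $\theta_D$ is pulled back from $D$. The
normalization matters to us, so we check it. With
$\CS(A)=\frac1{8\pi^2}\int\mathrm{tr}(A\wedge dA+\frac23A^3)$, a variation
through connections which are flat outside $U$ and of the form \eqref{eq:diag}
on $U$ gives
\begin{equation}\label{eq:variation}
   \delta\CS=-2\int_U\delta\theta\wedge d\theta=-\xi\,\delta a.
\end{equation}
This cancels $\delta\Phi_H=H'(a)\,\delta a$ exactly when $\xi=H'(a)$.

We also perturb on the summand $T^3$. There are two flat connections there, both
irreducible and non-degenerate. Their holonomies along the three circle factors
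are the quaternions $(\mathbf{i},\mathbf{j},\pm1)$. Their Chern--Simons values
are different, and we need to bring them together. Take a function $J$ on
$[0,1]$, constant near the ends, with $|J'|<1/2$. Form $\Phi_J$ as above, using
a solid torus parallel to $w'$. At a critical point on $T^3$, the holonomies
$x_1,x_2,x_3$ satisfy
\[
   x_3=\gamma(a/2),\qquad [x_1,x_3]=[x_2,x_3]=1,\qquad
   [x_1,x_2]=-\gamma(\pm J'(a)).
\]
If $0<a<1$, then $x_1$ and $x_2$ are diagonal and so commute, contradicting
$|J'|<1/2$. The critical points are therefore the same two connections as
before, and $\Phi_J$ is constant near each. Since $J(1)-J(0)$ can be any number
in $(-1/2,1/2)$, we can fix $J$ so that the two critical values are within
$\eta/2$ of each other modulo $\Z$. Put
\[
   f_\beta=\Phi_H+\Phi_J.
\]

A critical point of $\CS+f_\beta$ on $M$ is obtained by gluing critical points
on the two summands, and is always irreducible. Modulo gauge, the critical set
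consists of two copies of the space of representations of $\pi_1(E)$ (not their
conjugacy classes) satisfying $\rho(\mu^{2m}\lambda)=-\gamma(H'(a))$. This
equation excludes the central representations, and for the others it reads
$b\equiv\beta(a)$ modulo $\Z$. The abelian representations contribute two
$2$--spheres $\Sigma_n^\pm$ for each crossing $a_n$. If $\beta$ is clear, there
are no other critical points.

\begin{lem}\label{lem:values}
There is a constant $\kappa$, independent of $\beta$ and $n$, such that the
values of $\CS+f_\beta$ on $\Sigma_n^\pm$ are within $\eta/2$ of
$\kappa+\int_0^{a_n}(\beta-n)\,da$ modulo $\Z$.
\end{lem}

\begin{proof}
We integrate along a path, in the manner of \cite{KK}. For $a\in[0,1]$, let
$A_n(a)$ be the connection on $Y$ which is flat outside $U$, is abelian with
parameter $a$ on $E$, and has the form \eqref{eq:diag} on $U$ with
$\xi=n-\beta_*(a)$. These conditions are compatible because
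$\gamma(ma)=-\gamma(n-\beta_*(a))$. The critical point in question is
$A_n(a_n)$. By \eqref{eq:variation},
\[
   (\CS+\Phi_H)(A_n(a_n))
   =\CS(A_n(0))+\int_0^{a_n}(\beta_*-n)\,da+H(a_n),
\]
and the last two terms add up to $\int_0^{a_n}(\beta-n)\,da$.

Each $A_n(0)$ is pulled back by the map $Y\to S^2$ which collapses $E$ and
projects $V$ to its disk factor. Connections in the bundle on $S^2$ form an
affine space, and $\CS$ is constant on their pull-backs. So $\CS(A_n(0))$ is
independent of $n$ modulo $\Z$. Adding the two critical values from $T^3$ gives
the lemma.
\end{proof}

\begin{lem}\label{lem:even}
If $a_n$ is not a root, then the spheres $\Sigma_n^\pm$ are non-degenerate in
the sense of Morse--Bott, and have even index.
\end{lem}

\begin{proof}
The kernel of the Hessian is the first cohomology of the perturbed deformation
complex, which we compute by Mayer--Vietoris. On $Y$, the adjoint bundle splits
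into a real line and a complex line, and the latter has holonomy
$e^{2\pi ia_n}\ne1$ along $\mu$. A solution $\alpha$ of the linearized equation
on $V$ has $\iota_{\partial/\partial s}d_A\alpha=0$, because the perturbing
term is a multiple of $\nu$.

On the complex line, the covariant derivative along the circles of $V$ is
invertible. We can thus remove the $ds$--component of $\alpha$ by an
infinitesimal gauge transformation, and the equation then forces $\alpha=0$.
The cohomology of $\partial E$ with these coefficients vanishes, and so does
that of $E$, as $a_n$ is not a root. On the real line, the first cohomology
groups of $V$ and $E$ inject into that of $\partial E$, as the tangents to the
graph of $\beta$ and to the line $b=0$. These are transverse. So the critical
point on $Y$ is non-degenerate. Finally, when non-degenerate critical points on
$Y$ and $T^3$ are glued, Mayer--Vietoris along the $2$--sphere shows that the
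kernel on $M$ is the tangent space to the gluing parameters.

To find the parity of the index, alter $\beta$ slightly near those crossings
that are roots, so that no crossing is a root. The new profile need not be
clear. Near each of the other crossings $H$ changes only by a constant, so the
indices we want are unchanged. The $m$ abelian critical points on $Y$ are now
non-degenerate, and the irreducible ones form a compact set. A further small
holonomy perturbation, supported in the summand $Y$, makes the irreducible ones
non-degenerate \cite{Donaldson}. The abelian ones persist, by the equivariant
implicit function theorem. The critical set on $M$ is then Morse--Bott, and
consists of $2m$ spheres and finitely many copies of $\SO(3)$. Each sphere
contributes $\pm2$ to the Euler characteristic, according to the parity of its
index, and each $\SO(3)$ contributes $0$. By \eqref{eq:Euler} the total is
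$4m$, so every sphere has even index.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:minmax}]
By hypothesis and \eqref{eq:Euler}, we can fix an odd $d$ with $I_d\ne0$. Call
a holonomy perturbation $f$ \emph{regular} if the critical points of $\CS+f$
are irreducible and non-degenerate and the trajectory spaces are cut out
transversely. Any regular $f$, small or not, gives a complex which computes
$I_*$ and is finite-dimensional in each degree; see
\cite{BD,Donaldson,KM-knot}. Define $c_d(f)$ to be the least real number such
that some non-zero class in $I_d$ is represented by a combination of critical
points with $\CS+f\le c_d(f)$. It is the value of $\CS+f$ at a critical point
of degree $d$.

For two regular perturbations $f$ and $\tilde f$ we have
\begin{equation}\label{eq:Lipschitz}
   c_d(\tilde f)\le c_d(f)+\sup(\tilde f-f).
\end{equation}
Indeed, the continuation map counts downward gradient trajectories $A(t)$ of
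$\CS+f_t$, where $f_t=f+\chi(t)(\tilde f-f)$ and $\chi$ increases from $0$ to
$1$. Along such a trajectory,
\[
   \frac{d}{dt}(\CS+f_t)(A(t))\le\chi'(t)\sup(\tilde f-f).
\]
The additional time-dependent perturbation needed for transversality changes
the integral of this inequality by an arbitrarily small amount. The
continuation map is an isomorphism on $I_d$, so \eqref{eq:Lipschitz} follows.

Now let $\beta$ be clear. Add to $f_\beta$ a small holonomy perturbation which
restricts to a Morse function with two critical points on each sphere covered
by Lemma~\ref{lem:even}. Then add a much smaller generic one, to obtain a
regular perturbation $\hat f_\beta$. All its critical points near those spheres
have even degree. By compactness, its critical points of odd degree therefore
lie near spheres $\Sigma_n^\pm$ for which $a_n$ is a root. Take the additions
so small that $\sup|\hat f_\beta-f_\beta|<\eta/2$, and that each critical value
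of odd degree is within $\eta/2$ of the value of $\CS+f_\beta$ on such a
sphere, modulo $\Z$. Set
\[
   c(\beta)=c_d(\hat f_\beta)-\kappa.
\]
The first property follows from Lemma~\ref{lem:values}. The second follows from
\eqref{eq:Lipschitz}, since $f_{\tilde\beta}-f_\beta$ is an average of values
of the function $x\mapsto\int_0^x(\tilde\beta-\beta)$.
\end{proof}

\section{Proofs of the theorems}

\subsection{Moving the surgery line}

Suppose that $Y_r$ is $\SU(2)$--abelian, with $r=p/q\ge0$ in lowest terms. By
\cite{KM-Dehn}, we have $r>2$. Write
\[
   r/2=P/Q
\]
in lowest terms, so that $P>Q\ge1$. Then $Z$ misses the set
$\{Pa+Qb\in\Z\}$. For $p$ even, this is because
$\rho(\mu^p\lambda^q)=\gamma(Pa+Qb)$. For $p$ odd, a representation lying over
this set has $\rho(\mu^p\lambda^q)=\pm1$, and we can correct the sign by
multiplying $\rho$ by the non-trivial character $\pi_1(E)\to\{\pm1\}$. Thus $Z$
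misses the graph of
\[
   L_t(a)=(t-Pa)/Q
\]
for every integer $t$. This graph meets $b=0$ at the points $a=k/P$ with
$0<k<P$ and $k\equiv t\pmod Q$. By a \emph{class} we mean the set of integers
in $(0,P)$ with a given residue modulo $Q$. No class is empty.

Let $B$ be the set of integers $k\in(0,P)$ for which $k/P$ is a \emph{multiple}
root. It has three properties that we shall use:
\begin{enumerate}
\item[(B1)] $|B|\le g$;
\item[(B2)] whether $k$ belongs to $B$ depends only on $\gcd(k,P)$;
\item[(B3)] $B$ contains no multiple of $P/\ell$, for any prime power $\ell$
dividing $P$.
\end{enumerate}
The first holds because $\Delta$ has at most $2g$ zeros, and the second because
it has integer coefficients. For the third, a cyclotomic polynomial of
prime-power order takes a prime value at $1$, and so cannot divide $\Delta$.

\begin{lem}\label{lem:profiles}
Suppose $m\ge1$ and $P\le t\le(m+1)Q$, and let $\eta>0$. There is a clear
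profile $\beta_t$ of height $m$ such that:
\begin{enumerate}
\item $\int_0^1|\beta_t-L_t|<\eta$;
\item a crossing $a_n$ which is a root equals $k/P$ for some $k\in B$ with
$L_t(k/P)=n$;
\item $\sum_nN(a_n)\le\sum_{k\equiv t}N(k/P)$, the last sum being over the
class of $t$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $L_t$ maps $(0,1)$ into $(0,m+1)$. Since $\bar Z$ is compact, we
can turn $L_t$ into a clear profile by altering it on arbitrarily short
intervals at the two ends. Any new crossings are not roots, and $N$ vanishes at
them.

Suppose next that a crossing $k/P$ is a simple root. The abelian character is
the only character lying over $(k/P,0)$. By compactness of the character
variety, the part of $Z$ near this point therefore comes from the single arc of
irreducible characters that ends there. The image of that arc is connected and
misses the graph of $L_t$, so locally it lies on one side of the graph. Push
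the graph slightly to the other side. The profile remains clear, and the
crossing moves off the root. This does not increase $N$ at the crossing, since
$N$ is upper semicontinuous.
\end{proof}

\begin{prop}\label{prop:sequence}
If $\dim\Is(Y_{2m},w)>2m$, then there is a sequence of elements $k_t\in B$,
indexed by the integers $t$ with $P\le t\le(m+1)Q$, such that
\begin{equation}\label{eq:step}
   k_t\equiv t\pmod Q,\qquad k_{t+1}^2-k_t^2\in[0,2P]+2PQ\,\Z.
\end{equation}
\end{prop}

\begin{proof}
Take $\eta<1/(10PQ)$, and apply Proposition~\ref{prop:minmax} to the profiles
$\beta_t$. Its first part supplies a crossing $k_t/P$, with $k_t\in B$ and
$k_t\equiv t$. If $L_t(k/P)=n$, then
\[
   \int_0^{k/P}(L_t-n)\,da=\frac{k^2}{2PQ}.
\]
So $c(\beta_t)$ is within $2\eta$ of $k_t^2/(2PQ)$ modulo $\Z$. Since
$L_{t+1}-L_t=1/Q$, the second part, applied in both orders, gives
\[
   -3\eta\le c(\beta_{t+1})-c(\beta_t)\le1/Q+3\eta.
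\]
The integer $k_{t+1}^2-k_t^2$ is therefore at distance at most $10PQ\eta<1$
from the set in \eqref{eq:step}, and so belongs to it.
\end{proof}

\begin{cor}\label{cor:dichotomy}
\leavevmode
\begin{enumerate}
\item If a class $\mathcal{K}$ is disjoint from $B$, then $K$ is an instanton
L--space knot, $g\le|\mathcal{K}|$, and
\begin{equation}\label{eq:count}
   |\Delta''(1)|\le\sum_{k\in\mathcal{K}}N(k/P).
\end{equation}
\item If $B$ meets every class, then $g\ge Q$, and there is a sequence
$k_t\in B$ satisfying \eqref{eq:step}, indexed by $P\le t\le gQ$.
\end{enumerate}
\end{cor}

\begin{proof}
In the first case, put $m=|\mathcal{K}|$ and $t=Q+\max\mathcal{K}$. Then
$P\le t\le(m+1)Q$, but there is no candidate for $k_t$. So
$\dim\Is(Y_{2m},w)=2m$, and Corollary~\ref{cor:genus} applies. The inequality
is Corollary~\ref{cor:Casson} for the profile $\beta_t$.

In the second case, $g\ge|B|\ge Q$. Also $g\ge2$, because the involution
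$k\mapsto P-k$ acts freely on $B$. By Corollary~\ref{cor:genus}, the
proposition applies with $m=g-1$.
\end{proof}

\subsection{Solving the congruences}

For small slopes, the second alternative is excluded by elementary arithmetic.

\begin{prop}\label{prop:arith}
If $r<11$, then some class is disjoint from $B$.
\end{prop}

\begin{proof}
Suppose not, and take the sequence $k_t$ of Corollary~\ref{cor:dichotomy}. We
have $Q<P<11Q/2$, and $P$ is not a prime power, by (B3). Let $\ell$ be the
largest prime power dividing $P$.

\emph{Step 1: the case $Q\le6$.}
There are twelve possible pairs $(P,Q)$. For $(10,3)$, $(6,5)$, $(12,5)$,
$(14,5)$ and $(18,5)$, property (B3) already shows that $B$ misses the residue
$2$, $2$, $3$, $2$ and $4$ respectively. For each of the other seven, the table
takes two or three consecutive residues modulo $Q$. It lists the elements $k$
allowed by (B3) in each class, and the values taken by their squares.
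\[
\begin{array}{c|c|l|l}
(P,Q)&\text{residues}&k&k^2\bmod 2PQ\\ \hline
(14,3)&2;\,0&5,11;\ \ 3,9&25,37;\ \ 9,81\\
(15,4)&0;\,1&4,8;\ \ 1,13&16,64;\ \ 1,49\\
(21,5)&2;\,3&2,17;\ \ 8,13&4,79;\ \ 64,169\\
(22,5)&0;\,1&5,15;\ \ 1,21&5,25;\ \ 1\\
(26,5)&2;\,3&7,17;\ \ 3,23&29,49;\ \ 9\\
(21,4)&0;\,1;\,2&4,8,16,20;\ \ 1,5,13,17;\ \ 2,10
      &16,64,88;\ \ 1,25,121;\ \ 4,100\\
(24,5)&0;\,1;\,2&5,10,20;\ \ 1,11;\ \ 2,7,17,22
      &25,100,160;\ \ 1,121;\ \ 4,49
\end{array}
\]
In the first five rows, no step from the first class to the second satisfies
\eqref{eq:step}. In the last two rows, no step can arrive at the square $1$ in
the middle class, and no step can leave from the other squares in that class.
In every row, some listed class has only entries prime to $P$. So
$g\ge\varphi(P)$ by (B1) and (B2), where $\varphi$ is Euler's function. This
gives $gQ-P\ge Q+1$ in each case. The sequence is thus long enough to pass
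through any three consecutive classes, which is a contradiction.

\emph{Step 2: the possible jumps when $Q\ge7$.}
Use the coordinate $u=k-P/2$. A step $u\to u'$ of the sequence has
$u'-u=1+jQ$ for an integer $j$. Call it a \emph{jump} if $j\ne0$, and call $u$
and $u'$ its \emph{ends}. Put $e=|1+jQ|$ and $s=|u+u'|$. These are integers with
$e+s\le P-2$, so $|j|\le5$. The ends have absolute values $|e\pm s|/2$. We have
\[
   k'^2-k^2-P=(1+jQ)(u+u')+jPQ,
\]
and $es<P^2/4<2PQ-P$. So \eqref{eq:step} implies
\[
   es\le P\quad\text{($j$ even)},\qquad\quad
   P(Q-1)\le es\le P(Q+1)\quad\text{($j$ odd)}.
\]
If $j=\pm2$, then $s\le2$, and both ends have absolute value within $3/2$ of
$Q$. If $j=\pm4$, then $s\le1$, and both have absolute value within $1$ of
$2Q$.

If $j$ is odd, then $e(P-2-e)\ge P(Q-1)$, that is,
\[
   P(e-Q+1)\ge e(e+2).
\]
As $2P<11Q$ and $Q\ge7$, this fails for $e=Q\pm1$ and for $e=5Q\pm1$. For
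$e=3Q\pm1$ it gives $2P\ge9Q$, and then
\[
   Q+1<\frac{P(Q-1)}{3Q+1}\le s\le\frac{P(Q+1)}{3Q-1}
   <\frac{11Q}{6}+\frac{13}{5}.
\]
So one end of an odd jump has absolute value greater than $2Q$. The absolute
value $v=(e-s)/2$ of the other satisfies
\begin{equation}\label{eq:inner}
   \tfrac{7}{12}Q-\tfrac95<v<Q.
\end{equation}
In particular:
\begin{enumerate}
\item[(i)] no jump has an end with $Q+\frac32<|u|<2Q-1$.
\end{enumerate}
Put $(\tau_0,z)=(2,0)$ if $P$ is even, and $(\tau_0,z)=(5/2,P/(2\ell))$ if $P$
is odd. By (B3), the sequence never visits $u=\pm z$. If $P$ is odd then
$\ell\ge5$, so in both cases $z<Q-3/2$. We claim:
\begin{enumerate}
\item[(ii)] no jump has an end with $|u|\le\tau_0$ or with $|u|<z$.
\end{enumerate}
This is clear for even jumps, and follows from \eqref{eq:inner} if $P$ is even.
Suppose that $P$ is odd and an odd jump exists. Then $P\ge9Q/2>15$, so
$\ell\ge7$ and $z<11Q/28$. Now \eqref{eq:inner} gives $v>z-1$, and hence
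$v\ge z$, since $v-z$ is an integer. It also gives $v>5/2$ when $Q\ge8$. When
$Q=7$ we have $P\le37$, so $s\le14$ and $v\ge3$. This proves (ii).

\emph{Step 3: following the sequence for one period.}
Put $\tau=t-P/2-3Q\in P/2+\Z$, and write $u_\tau=k_t-P/2$. Since $g\ge7$ and
$P<6Q$, this is defined for $0\le\tau\le Q$. We have
\[
   u_\tau=\tau+i_\tau Q
\]
for integers $i_\tau$. The ends of an even jump are within $3/2$ of multiples of
$Q$. So for $\tau_0\le\tau\le Q-\tau_0$ the only jumps have $j=\pm3$, and
$i_\tau$ has a constant residue $i$ modulo $3$ on this range. From
$|u_\tau|<11Q/4-1<3Q-\tau_0$ we obtain
\[
   |i_{\tau_0}|\le2,\qquad |i_{Q-\tau_0}+1|\le2.
\]

If $i=0$, then $u_{\tau_0}=\tau_0$. By (ii), we have $u_\tau=\tau$ for
$0\le\tau\le\max(\tau_0,z)$, so the sequence visits $z$. If $i=2$, then
$u_{Q-\tau_0}=-\tau_0$, and in the same way $u_{Q-z}=-z$. Both are impossible.

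If $i=1$, then $u_{\tau_0}$ is $Q+\tau_0$ or $-2Q+\tau_0$. By (i), the sequence
moves by unit steps through the whole interval in (i), and one step beyond it
on each side. Up to an overall sign, it therefore visits every $u\in P/2+\Z$
with $Q+1\le u<2Q$. So $B$ contains $Q-1$ consecutive integers, and (B3) gives
$P/\ell\ge Q$. Hence $\ell\le5$, so $P$ divides $60$. Also $P\ge7\ell$, which
leaves only $P=60$, and then $Q=11$. But now the sequence visits $u=15$ or
$u=-15$. That is, $B$ contains $45$ or $15$, contrary to (B3).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Suppose that $Y_r$ is $\SU(2)$--abelian and $0\le r<11$. The points $k/P$ of a
class are evenly spaced, with spacing
\[
   h=Q/P>2/11.
\]
So a class has at most six elements. By Proposition~\ref{prop:arith} and
Corollary~\ref{cor:dichotomy}, the knot $K$ is an instanton L--space knot with
$g\le6$, and \eqref{eq:count} holds for some class. We assume $3\le g\le6$ and
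derive a contradiction.

By Theorem~\ref{thm:Lknots}, $\Delta-1$ is a sum of distinct terms
$(t^{j+1}+t^{-j-1})-(t^j+t^{-j})$ with $0\le j\le g-1$, among which $j=g-1$
occurs. So there is a set $S$ of positive odd integers, with largest element
$2g-1$, such that
\begin{equation}\label{eq:sines}
   \Delta(e^{2\pi ia})=1-4\sin(\pi a)\sum_{n\in S}\sin(n\pi a),\qquad
   \Delta''(1)=2\sum_{n\in S}n.
\end{equation}
Order the points of a class by their distance from $1/2$. The $(i+1)$st is at
distance at least $ih/2\ge i/11$. So \eqref{eq:count} gives
\begin{equation}\label{eq:W}
   \Delta''(1)\le W:=N(\tfrac1{22})+N(\tfrac3{22})+\dots+N(\tfrac{11}{22}).
\end{equation}

Let $s_0$ be the sum of the elements of $S$ other than $2g-1$, so that
$\Delta''(1)=4g-2+2s_0$. Since all elements of $S$ are at most $11$, the
function of $a$ in \eqref{eq:sines} has negative derivative on $(0,1/22]$. Thus
$N(1/22)\le1$ and $W\le5g+1$, which forces $s_0\le4$. The value of the function
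at $1/22$ is then at least $1-\frac{4\pi}{22}(1+\frac{4\pi}{22})>0$. So
$N(1/22)=0$, and therefore $W\le5g$ and $2s_0\le g+2$.

This leaves twelve sets $S$. For each of them, the table gives the signs of
$\Delta(e^{2\pi ia})$ at $a=3/22$, $5/22$, $7/22$, $9/22$ and $11/22$. They are
computed from \eqref{eq:sines}, for which it is enough to know that
$\sin(j\pi/22)$ is $0.142$, $0.415$, $0.655$, $0.841$, $0.959$ to three places
for $j=1,3,5,7,9$. The sign at $a$ is $(-1)^{N(a)}$, and $N$ is non-decreasing
on $(0,1/2]$ and at most $g$. Working from right to left gives the upper bounds
shown.
\[
\begin{array}{l|c|c|c|c}
S&\text{signs}&N\le&W\le&\Delta''(1)\\ \hline
\{5\}&{-}\,{+}\,{+}\,{+}\,{-}&1,2,2,2,3&10&10\\
\{1,5\}&{-}\,{+}\,{+}\,{-}\,{-}&1,2,2,3,3&11&12\\
\{7\}&{+}\,{+}\,{-}\,{-}\,{+}&2,2,3,3,4&14&14\\
\{1,7\}&{+}\,{+}\,{-}\,{-}\,{+}&2,2,3,3,4&14&16\\
\{3,7\}&{-}\,{+}\,{-}\,{+}\,{+}&1,2,3,4,4&14&20\\
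\{9\}&{+}\,{+}\,{-}\,{+}\,{-}&2,2,3,4,5&16&18\\
\{1,9\}&{+}\,{-}\,{-}\,{+}\,{-}&2,3,3,4,5&17&20\\
\{3,9\}&{+}\,{-}\,{-}\,{+}\,{+}&2,3,3,4,4&16&24\\
\{11\},\{1,11\},\{3,11\},\{1,3,11\}
   &{+}\,{-}\,{+}\,{-}\,{+}&2,3,4,5,6&20&\ge22
\end{array}
\]
Only $\{5\}$ and $\{7\}$ are compatible with \eqref{eq:W}. In these two cases
$t^g\Delta(t)$ is the product of the twelfth cyclotomic polynomial with the
sixth or the tenth, respectively. All roots are simple, so $B$ is empty and
\eqref{eq:count} holds for \emph{every} class. Its right-hand side is the sum,
over the roots $x<1/2$, of the number of points $k/P$ of the class in
$[x,1-x]$.

For $S=\{7\}$, these roots are $1/12$, $1/10$, $3/10$ and $5/12$. The four
intervals contain at most $5$, $5$, $3$ and $1$ points, and each bound must be
attained to reach $14$. But the class of $0$ has at most four points in
$[1/10,9/10]$, because $5h>9/10$.

For $S=\{5\}$, the roots are $1/12$, $1/6$ and $5/12$. The three intervals
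contain at most $5$, $4$ and $1$ points, and again each bound must be attained.
Take the class of $\lfloor P/2\rfloor$, and put $a=\lfloor P/2\rfloor/P$. As
$a-2h<1/6$, there can be four points in $[1/6,5/6]$ only if $a+2h\le5/6$. Since
$a\ge\frac12-\frac1{2P}$, this requires $12Q-3\le2P\le11Q-1$, whose only
solution is $(P,Q)=(5,1)$. In that case the class has just four elements, so it
cannot have five points in $[1/12,11/12]$.

We conclude that $g\le2$, so $K$ is $T_{2,3}$ or $T_{2,5}$ by
Theorem~\ref{thm:Lknots}. For odd $n\ge3$, the rational slopes giving
$\SU(2)$--abelian surgeries on $T_{2,n}$ are exactly $2n$ and $2n+1/j$ for
non-zero integers $j$; see \cite{SZ,SZ-men}. This gives both directions of the
theorem. \qed

\subsection{Proof of Theorem~\ref{thm:discrete}}

Fix $R>2$, and suppose that $Y_r$ is $\SU(2)$--abelian with $2<r\le R$. It is
enough to prove the conclusion when $P$ exceeds a bound depending only on $R$,
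for this excludes finitely many slopes in $(2,R]$. As $Q\ge2P/R$, we may assume
that $Q\ge R/2+1$.

Suppose first that $B$ meets every class. The sequence of
Corollary~\ref{cor:dichotomy} then has at least $Q^2-P+1\ge Q$ terms. Consider a
jump, from $k$ to $k'=k+1+jQ$ with $j\ne0$, and put $y=k+k'\in(0,2P)$. Condition
\eqref{eq:step} says that
\[
   0\le y+Q(jy-2Pn)\le2P
\]
for some integer $n$. Hence
\[
   |j|\le R/2,\qquad |jy-2Pn|\le R,\qquad |n|\le|j|+1.
\]
The three integers $j$, $n$ and $jy-2Pn$ determine $y$, and so determine $k$.
The number of values of $k$ from which a jump can start is therefore at most
some constant $A$, depending only on $R$.

The first $Q$ terms of the sequence are distinct, so there are at most $A$
jumps among them. Thus $B$ contains at least $Q/(A+1)$ consecutive integers. By
(B3), every prime power $\ell$ dividing $P$ satisfies $P/\ell>Q/(A+1)$, so
$\ell<(A+1)R/2$. This bounds $P$ in terms of $R$.

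For larger $P$, some class is disjoint from $B$, and
Corollary~\ref{cor:dichotomy} gives $g\le R/2+1$. An element of the class of $0$
has the form $k=jQ$ with $0<j<r/2$, and $e^{2\pi ik/P}$ then has order at least
$2P/R$. By (B1) and (B2), such an element can belong to $B$ only if Euler's
function of this order is at most $R/2+1$. That bounds $P$ once more. So for all
sufficiently large $P$, the class of $0$ is disjoint from $B$. It has fewer than
$r/2$ elements, so Corollary~\ref{cor:dichotomy} shows that $K$ is an instanton
L--space knot with $2g<r$. By Theorem~\ref{thm:Lknots}, the knot is fibered and
$Y_r$ is an instanton L--space. Negative slopes follow by taking mirror images.
\qed

\end{document}
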